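\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{L^1\to L^\infty}
\newcommand{\Ima}{\operatorname{Im}}

\title[Decay estimates for degenerate symbols]{Sharp decay estimates for Schr\"odinger operators with degenerate symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $L^1$--$L^\infty$ decay of $e^{-itH}P_{ac}(H)$ for $H=P(D)+V$ on $\R^n$, where $P$ is any convex elliptic polynomial and $V$ is any real Schwartz potential. There is no assumption on the dimension, on the degeneracy of $P$, on threshold resonances or on embedded eigenvalues. The norm is comparable, from above and from below, to the sum of the free norm and the local decay norm. Its decay exponent is given by an explicit formula in terms of the solutions of $Hu=0$. Convexity cannot be omitted. For every elliptic polynomial with finitely many critical points we also obtain complete threshold expansions of the resolvent, finiteness of the point spectrum and local decay estimates. This removes the nondegeneracy condition from Murata's theory.
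\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}
We study the long time behaviour of $e^{-itH}$ for the operator
\[
H=H_0+V(x),\qquad H_0=P(D),\quad D=-i\nabla,
\]
on $L^2(\R^n)$. Here $V$ is real and rapidly decreasing, and $P$ is a real polynomial of degree $d\ge2$ which is \emph{elliptic}, in the sense that $P(\xi)\ge c|\xi|^d-C$. The basic question is whether $e^{-itH}P_{ac}(H)$ decays from $L^1$ to $L^\infty$ as fast as $e^{-itH_0}$, and if not, how much is lost. The answer depends on the resolvent near the \emph{thresholds}, that is, the critical values of $P$.

For $P=|\xi|^2$, threshold expansions go back to Jensen and Kato \cite{JK}, and dispersive estimates to Journ\'e, Soffer and Sogge \cite{JSS}; see also \cite{Ya,Sc}. Murata \cite{Mu} obtained expansions and local decay for general $P(D)+V$ under the condition
\begin{equation}\label{murata}
\det\big[\partial_i\partial_jP(\xi_0)\big]\ne0\qquad\text{whenever }\nabla P(\xi_0)=0.
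\end{equation}

The simplest symbol violating \eqref{murata} is $|\xi|^4$, and it has been treated one dimension at a time: see \cite{GT} for $n=4$, \cite{EGT} for $n=3$ and \cite{SWY} for $n=1$. For $n=2$, Li, Soffer and Yao \cite{LSY} proved the rate $|t|^{-1/2}$ when zero is regular or a resonance of the first kind. For stronger resonances they had to insert powers of $H$, and these cases were recently taken up by Wan and Yao \cite{WY}. For $P=|\xi|^{2m}$, local decay was studied in \cite{FSWY}, kernel estimates in odd dimensions in \cite{CHHZ1,CHHZ2}, and wave operators in \cite{EG,CSWY1,CSWY2}. These works rely on the explicit radial kernel of $((-\Delta)^m-z)^{-1}$, and their dispersive estimates assume that $H$ has no positive eigenvalues.

For a general degenerate symbol there is no explicit kernel. The threshold can be anisotropic, the level sets can have flat points, and the free decay rate need not be governed by the threshold at all. Free estimates for homogeneous symbols with convex level sets are due to Zheng, Yao and Fan \cite{ZYF}. We are not aware of a corresponding perturbed theory. In this paper we give the exact decay rate for all convex elliptic symbols, and a threshold theory for all elliptic symbols with finitely many critical points.

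\subsection{Main results}
We write $a\lesssim b$ if $a\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. Throughout, $w$ is a fixed positive Schwartz function with $|V|\lesssim w^2$. Such a weight exists for every bounded rapidly decreasing $V$. Constants may depend on $P$, $V$ and $w$.

Suppose that $P$ is convex. It has exactly one critical point, and we normalize so that $P(0)=0$ and $\nabla P(0)=0$. By a theorem of Schulz \cite{Sz}, after a rotation there are even integers $2\le a_1\le\dots\le a_n\le d$ such that
\begin{equation}\label{schulz}
\lambda^{-1}P(\lambda^{1/a_1}\xi_1,\dots,\lambda^{1/a_n}\xi_n)\to P_0(\xi)\qquad(\lambda\to0),
\end{equation}
where $P_0$ is a convex polynomial which is positive for $\xi\ne0$. Put
\[
\gamma=\sum_j\frac1{a_j},\qquad \la\alpha\ra=\sum_j\frac{\alpha_j}{a_j}\quad(\alpha\in\mathbb N^n),\qquad \varrho(x)=1+\sum_j|x_j|^{a_j}.
\]
The free group satisfies $\|e^{-itH_0}\|_{\LL}\sim|t|^{-\sigma}$ for $|t|\ge1$, with a rational $\sigma\in[n/d,\gamma]$ determined by the volumes of the caps of the graph of $P$ (Lemma \ref{caps} and Proposition \ref{free}).

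\begin{theorem}\label{main}
Let $n\ge1$, let $P$ be a convex elliptic polynomial, and let $V\in\cS(\R^n)$ be real. Then for all $t\ne0$,
\begin{equation}\label{equiv}
\|e^{-itH}P_{ac}(H)\|_{\LL}\sim\|e^{-itH_0}\|_{\LL}+\|w\,e^{-itH}P_{ac}(H)\,w\|_{L^2\to L^2}.
\end{equation}
Moreover:

(i) Both sides are comparable to $|t|^{-n/d}$ for $|t|\le2$, and to $|t|^{-\kappa_*}(\log|t|)^{l_*}$ for $|t|\ge2$, with a rational $\kappa_*\in[0,\sigma]$ and an integer $l_*$.

(ii) If $V$ is replaced by $V+gw^2$, then for all real $g$ outside a discrete set the last term in \eqref{equiv} can be omitted.
\end{theorem}

The exponent $\kappa_*$ can be read off from the zero energy solutions. For a bounded solution $u\ne0$ of $Hu=0$, let $\theta(u)=\sup\{\theta:\ |u|\lesssim\varrho^{-\theta}\}$.

\begin{theorem}\label{class}
In Theorem \ref{main},
\[
\kappa_*=\min\Big(\{\sigma\}\cup\big\{|\gamma-2\theta(u)|:\ Hu=0,\ 0<\theta(u)<\gamma\big\}\Big).
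\]
Each value $\theta(u)\in(0,\gamma)$ has the form $\gamma-1+\la\alpha\ra$ for some multi-index $\alpha$.
\end{theorem}

For $\Delta^2$ in the plane, $\gamma=\sigma=\frac12$ and the only possible value of $\theta(u)$ in $(0,\gamma)$ is $\frac14$. Thus $\kappa_*=\frac12$, unless some solution decays exactly like $|x|^{-1}$, in which case $\kappa_*=0$. For $\Delta^2-\partial_1^2$ in the plane, $\gamma=\sigma=\frac34$, and $\kappa_*$ is either $\frac34$ or $\frac14$.

The next theorem needs neither convexity nor \eqref{murata}. Let $R(z)=(H-z)^{-1}$.

\begin{theorem}\label{general}
Let $P$ be an elliptic polynomial with finitely many critical points, and let $V$ be real, bounded and rapidly decreasing.

(i) $H$ has finitely many eigenvalues, counted with multiplicity, and no singular continuous spectrum.

(ii) For each $E_0\in\R$ there is a complete, termwise differentiable expansion
\[
wR(E_0+z)w\sim\sum_{j\ge-q}z^{j/q}F_j(\log z),\qquad z\to0,\ \Ima z\ge0,
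\]
where $q\in\mathbb N$ and the $F_j$ are operator valued rational functions.

(iii) $\|we^{-itH}P_{ac}(H)w\|_{L^2\to L^2}\lesssim(\log|t|)^{-1}$ for $|t|\ge2$. If $V$ is replaced by $V+gw^2$, then for all real $g$ outside a discrete set the bound improves to $|t|^{-1}(\log|t|)^{-2}$.
\end{theorem}

Finally, Theorem \ref{main} is false for general elliptic symbols.

\begin{theorem}\label{counter}
For every integer $N\ge4$ there are an elliptic polynomial $P$ on $\R$ and a real $V\in C_c^\infty(\R)$ with the following properties. One has $\|e^{-itH_0}\|_{\LL}\lesssim|t|^{-1/3}$ for $|t|\ge1$. For all small $g\ne0$, the operator $H=H_0+gV$ satisfies
\[
\limsup_{t\to\infty}t^{1/N}\|e^{-itH}P_{ac}(H)\|_{\LL}=\infty,
\]
although its local decay at the energies responsible for this is rapid.
\end{theorem}

\begin{remark}\rm
(i) For $P=|\xi|^{2m}$ our results overlap with the works cited above, which assume less decay and smoothness of $V$. We do not try to optimize these assumptions. Some smoothness is necessary in high dimensions \cite{EGG}.

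(ii) Both rates in Theorem \ref{general}(iii) are attained by $-\Delta+V$ in the plane \cite{Mu}. The finiteness of the critical set cannot be dropped: for $P=(|\xi|^2-1)^2$ and $n\ge2$, attractive potentials create infinitely many eigenvalues \cite{LSW}.
\end{remark}

\subsection{The outline of proof}
We never compute a coefficient of a resolvent expansion. By resolution of singularities, the free resolvent has an expansion in powers and logarithms whose singular terms have finite rank. Inversion then reduces to one scalar determinant, and the bound $\|R(z)\|\le1/\Ima z$ shows that this determinant is not flat. Self-adjointness is used for a similar purpose in the iteration of Jensen and Nenciu \cite{JN}, and a Fredholm theory for convergent series of this type was developed by M\"uller and Strohmaier \cite{MS}.

Once the expansion exists, bounds on the imaginary axis extend to the real axis. The same trivial resolvent bound then shows that the rescaled scattering amplitude is bounded at low energy for \emph{every} potential. Resonances therefore affect only the near field of the generalized eigenfunctions, and we prove that the near field is controlled everywhere by its size on a fixed ball.

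Convexity enters through the far field. Solving $P(\xi)=E$ for one frequency variable gives a concave function of $E$ and the remaining variables. The phase of a wave that has been scattered any number of times is a positive combination of such functions, so its curvatures cannot cancel. The estimate of Bruna, Nagel and Wainger \cite{BNW} then gives the free rate. Theorem \ref{counter} is obtained by making two curvatures cancel.

Section \ref{s2} states the resolvent expansions, and Section \ref{s3} proves Theorem \ref{main}. Section \ref{s4} proves the expansions and Theorem \ref{general}. Theorems \ref{class} and \ref{counter} are proved in Sections \ref{s5} and \ref{s6}.

\section{Resolvent asymptotic expansions near thresholds}\label{s2}

We write $\la f,g\ra=\int\bar fg$, $e_\xi=e^{ix\cdot\xi}$ and $\hat f(\xi)=\la e_\xi,f\ra$. Also $R_0(z)=(H_0-z)^{-1}$ and $R_0^\pm(E)=R_0(E\pm i0)$.

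\subsection{The free resolvent}
Let $p$ range over a bounded set of real polynomials of degree at most $d$, and let $b(\xi,E)$ be smooth and supported in a small cube, which we call a \emph{patch}. The patch is \emph{nonresonant} if $|p(\xi)-E|\ge c$ on it. It is \emph{resonant} if it lies close to a point of $\{p=E\}$ at which $|\nabla p|\ge c$. In the resonant case we rotate so that $\partial_np\gtrsim1$, write $\xi=(\xi',\xi_n)$, and solve $p(\xi)=E$ as $\xi_n=h(E,\xi')$.

\begin{lemma}\label{graph}
On a resonant patch, for $r\in\R$,
\[
\int\frac{e^{ir\xi_n}\,b(\xi,E)}{p(\xi)-E-i0}\,d\xi_n=e^{irh(E,\xi')}\,\Theta(r;E,\xi'),\qquad
|\partial^\alpha_{E,\xi'}\Theta|\le C_{\alpha,N}\big(1+\max(-r,0)\big)^{-N}.
\]
As $r\to+\infty$, $\Theta$ converges rapidly to the value of $2\pi i\,b/\partial_np$ at $\xi_n=h$. On a nonresonant patch the formula holds with $h=0$ and with $\Theta$ rapidly decreasing in $|r|$.
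\end{lemma}

\begin{proof}
Put $\xi_n=h+u$. Then $p-E=u\,p_1$ with $p_1$ smooth and positive. With $\tilde b=b/p_1$,
\[
\Theta=\int\frac{e^{iru}\tilde b}{u-i0}\,du=i\int_{-\infty}^r\Big(\int e^{ir'u}\tilde b\,du\Big)dr',
\]
and the inner integral is a Schwartz function of $r'$. The nonresonant case is clear.
\end{proof}

For large $\lambda=\mu^d$ we apply this to $p(\xi)=\lambda^{-1}P(\mu\xi)$. At transverse frequency $\mu\xi'$, a piece of $R_0^+(\lambda E)$ localized to a patch is convolution in $x_n$ with
\begin{equation}\label{conv}
(2\pi)^{-1}\mu^{1-d}e^{i\mu x_nh(E,\xi')}\Theta(\mu x_n;E,\xi').
\end{equation}
Plancherel's theorem in $x'$ gives the familiar bounds (cf.\ \cite{Ag})
\begin{equation}\label{agmon}
\|\la x\ra^{-N}\partial_E^jR_0^\pm(E)\la x\ra^{-N}\|_{L^2\to L^2}\lesssim E^{-(j+1)(1-1/d)},\qquad N>j+\tfrac12,\quad E\gg1.
\end{equation}

\subsection{The resolvent expansions}

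\begin{definition}\rm
A Banach space valued function $f$ belongs to $\cA$ if it is holomorphic in a half disc $\{|z|<\eps,\ \Ima z>0\}$, is smooth up to the real axis for $z\ne0$, and satisfies
\[
\partial_z^k\Big(f(z)-\sum_{j_0\le j\le J}z^{j/q}f_j(\log z)\Big)=O(|z|^{J/q-k})\qquad(z\to0)
\]
for all $J$ and $k$. Here $q\in\mathbb N$, $j_0\in\mathbb Z$, and each $f_j$ is a vector valued polynomial divided by a scalar polynomial. We call $f$ \emph{flat} if all $f_j$ vanish.
\end{definition}

The class $\cA$ is closed under sums and products. By the geometric series, it contains the reciprocal of each nonflat scalar element. It also contains $(K_0+K_1(z))^{-1}$ if $K_0$ is a fixed invertible operator and $K_1\in\cA$ is $O(|z|^\eps)$.

A nonflat $f\in\cA$ has a leading term:
\begin{equation}\label{lead}
f(z)=z^r(\log z)^l\big(f_*+O(|\log z|^{-1})\big),\quad f_*\ne0,\qquad \|\partial_z^kf\|\lesssim|z|^{r-k}|\log z|^l.
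\end{equation}
Consequently, for $f\in\cA$ and $s\in\R$,
\begin{equation}\label{principle}
\|f(i\lambda)\|\lesssim\lambda^s\ \ (\lambda\to0^+)\quad\Longrightarrow\quad\|\partial_z^kf(z)\|\lesssim|z|^{s-k}\ \ (z\to0,\ \Ima z\ge0).
\end{equation}

We allow perturbations $W=wUw$, where $U$ is a bounded operator on $L^2$. For a potential, $U=V/w^2$. Fix $E_0\in\R$ and set
\[
G(z)=wR_0(E_0+z)w,\qquad M(z)=1+G(z)U,\qquad F(z)=w(H_0+W-E_0-z)^{-1}w.
\]
If $\Ima U\le0$ and $\Ima z>0$, the resolvent identity gives
\begin{equation}\label{MF}
F=M^{-1}G,\qquad M^{-1}=1-FU,\qquad \|F(z)\|\lesssim1/\Ima z.
\end{equation}

\begin{theorem}\label{expansion}
Let $P$ be elliptic with finitely many critical points, and let $\Ima U\le0$. Then $G$, $M^{-1}$ and $F$ belong to $\cA$. Suppose in addition that $U=U^*$, and let $\Pi$ be the eigenprojection of $H_0+W$ at $E_0$. Then $\Pi$ has finite rank. If $E_0$ is not a threshold, then $F(z)+z^{-1}w\Pi w$ is smooth up to $z=0$.
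\end{theorem}

The proof is given in Section \ref{s4}. Let $U=U^*$. The theorem shows that the eigenvalues of $H_0+W$ have finite multiplicity and no finite accumulation point. By \eqref{agmon}, $M$ is invertible at large energies, so there are no large eigenvalues. The boundary values of $F$ are continuous outside a finite set, so there is no singular continuous spectrum. This gives parts (i) and (ii) of Theorem \ref{general}.

\section{The proof of Theorem \ref{main}}\label{s3}

In this section $P$ is convex and normalized as in \eqref{schulz}. The letters $\lambda$ and $\nu$ denote dyadic numbers. We fix $0\le\phi\in C_c^\infty((\frac12,2))$ with $\sum_\lambda\phi(E/\lambda)=1$ for $E>0$. Put
\[
\delta_\lambda=\operatorname{diag}(\lambda^{1/a_j})\ \ (\lambda\le1),\qquad \delta_\lambda=\lambda^{1/d}I\ \ (\lambda\ge1),\qquad P_\lambda(\xi)=\lambda^{-1}P(\delta_\lambda\xi).
\]
The closure $\mathcal P$ of the family $\{P_\lambda\}$ is compact. It consists of convex polynomials which vanish at $0$ and are positive elsewhere. At energy $\lambda$ we use the rescaled variables
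\[
p=P_\lambda,\qquad s=\lambda t,\qquad X=\delta_\lambda x,\qquad Y=\delta_\lambda y .
\]

\subsection{The decay estimates for the free case}
For a smooth convex function $f$ let
\[
D_f(\xi,\eta)=f(\eta)-f(\xi)-\nabla f(\xi)\cdot(\eta-\xi),\qquad B_f(\xi,\eps)=\{\eta:D_f(\xi,\eta)\le\eps\}.
\]
Define
\[
\omega(t)=\sup_\xi|B_P(\xi,1/|t|)|,\qquad \omega_p(s)=\sup_{p(\xi)\le9}|B_p(\xi,1/|s|)|.
\]
Convexity gives $|B_f(\xi,C\eps)|\le C^n|B_f(\xi,\eps)|$ for $C\ge1$. We also have
\begin{equation}\label{scale}
\la s\ra^{-n/2}\lesssim\omega_p(s),\qquad \det\delta_\lambda\cdot\omega_{P_\lambda}(\lambda t)\le\omega(t).
\end{equation}
Let $p$ be a convex polynomial of degree at most $d$, and let $e$ be a unit vector. Then $D_p(\xi,\xi+re)$ increases with $r>0$. Since all norms on polynomials of degree at most $d$ are equivalent,
\begin{equation}\label{poly}
D_p(\xi,\xi+re)\sim\sum_{k=2}^d|\partial_e^kp(\xi)|\,r^k.
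\end{equation}
No $p\in\mathcal P$ is affine on a line. By compactness, $D_p(\xi,\eta)\gtrsim|\xi-\eta|^d$ on bounded sets, uniformly for $p\in\mathcal P$.

The second part of the next lemma expresses the semicontinuity of the multitype; compare \cite{ISS}.

\begin{lemma}\label{caps}
(i) We have $\omega(t)\sim|t|^{-n/d}$ for $|t|\le1$. For $|t|\ge1$ we have $\omega(t)\sim|t|^{-\sigma}$, with a rational $\sigma\in[n/d,\gamma]$.

(ii) We have $|B_P(\xi,\eps)|\lesssim\eps^\gamma$ for $\eps\le1$ and $\xi$ near $0$.
\end{lemma}

\begin{proof}
(i) Ellipticity and \eqref{poly} give $D_P(\xi,\eta)\gtrsim|\xi-\eta|^d$ everywhere, so $\omega(t)\lesssim|t|^{-n/d}$. The choice $\xi=0$ gives $\omega(t)\gtrsim|t|^{-n/d}$ for $|t|\le1$, and $\omega(t)\gtrsim|t|^{-\gamma}$ for $|t|\ge1$. The volume of a convex body is comparable to that of the largest inscribed simplex. Hence $\omega$ is comparable to a semialgebraic function of $|t|$, and therefore to a rational power at infinity.

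(ii) Near $0$ we have $P(\xi)\sim\sum|\xi_j|^{a_j}$. So on any line through $0$ in the span $Z_j$ of the first $j$ axes, $P$ vanishes to order at most $a_j$. By continuity and \eqref{poly}, $D_P(\xi,\xi+\eta)\gtrsim|\eta|^{a_j}$ for $\xi$ near $0$ and $\eta\in Z_j$ with $|\eta|\le1$.

By \eqref{poly}, the set $B_P(\xi,\eps)-\xi$ is comparable to its reflection. By John's theorem it is therefore comparable to a centered ellipsoid, with semiaxes $r_1\le\dots\le r_n$. The span of the axes of lengths $r_j,\dots,r_n$ meets $Z_j$ nontrivially. Hence $r_j\lesssim\eps^{1/a_j}$.
\end{proof}

We need the estimate of \cite{BNW} with uniform constants, so we include the proof.

\begin{lemma}\label{bnw}
Let $\Phi$ be convex on a closed cube $\Omega\subset\R^n$ of side at most $1$. Suppose that for some $\Lambda>0$,
\[
|\partial^\alpha\Phi|\le C_\alpha\Lambda\quad(|\alpha|\ge2),\qquad D_\Phi(\zeta_0,\zeta)\ge c\Lambda|\zeta-\zeta_0|^d .
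\]
Then for $a$ compactly supported in the interior of $\Omega$,
\[
\Big|\int e^{\pm i\Phi}a\,d\zeta\Big|\lesssim\|a\|_{C^{n+1}}\sup_{\zeta_0\in\Omega}|B_\Phi(\zeta_0,1)|.
\]
\end{lemma}

\begin{proof}
Use polar coordinates centered at a point $\zeta_0$ where $\Phi$ attains its minimum on $\Omega$. On a ray, $f(r)=\Phi(\zeta_0+re)-\Phi(\zeta_0)$ is convex and increasing, and $f(r)\ge D_\Phi(\zeta_0,\zeta_0+re)\ge c\Lambda r^d$.

Let $f_d$ be the Taylor polynomial of $f$ of degree $d$ at $0$. Then $|r^k(f-f_d)^{(k)}(r)|\lesssim\Lambda r^{d+1}\lesssim f(r)$ for each $k\ge0$. In particular $\sup_{[0,r]}|f_d|\lesssim f(r)$, and Markov's inequality for $f_d$ gives
\[
|r^kf^{(k)}(r)|\lesssim f(r)\le rf'(r).
\]
Let $r_1(e)$ be the length of the part of the ray in $\Omega$ on which $f\le1$. Beyond it we have $f(r)\ge r/r_1$. Integrating by parts $n+1$ times in that region, we obtain $|\int e^{\pm if}a\,r^{n-1}dr|\lesssim\|a\|_{C^{n+1}}r_1^n$. Finally $\int r_1(e)^n\,de\lesssim|B_\Phi(\zeta_0,1)|$.
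\end{proof}

Let $h$ be the function of Lemma \ref{graph} for some $p\in\mathcal P$, on a patch where $\frac18\le p\le8$. The map $\xi\mapsto\zeta=(p(\xi),\xi')$ is a diffeomorphism there, and $\nabla h=(1,-\nabla'p)/\partial_np$. This gives the identity
\[
D_{-h}(\zeta_0,\zeta)=D_p(\xi_0,\xi)/\partial_np(\xi_0).
\]
Thus $h$ is concave, $\partial_Eh\sim1$, and $-h$ has the same caps as $p$ up to constants. Since $D_f$ is linear in $f$, Lemma \ref{bnw} yields
\begin{equation}\label{concave}
\Big|\int e^{i(\Lambda h+g)}a\,dE\,d\xi'\Big|\lesssim\omega_p(\Lambda)\|a\|_{C^{n+1}}
\end{equation}
for $\Lambda>0$ and \emph{every} concave function $g$ with $|\partial^\alpha g|\lesssim\Lambda$ for $|\alpha|\ge2$.

\begin{lemma}\label{waves}
Let $p\in\mathcal P$, and let $b$ be smooth and supported where $\frac12\le E\le2$ and $\frac18\le p(\xi),p(\eta)\le8$. Put
\begin{align*}
I_1^\pm&=\iint\frac{e^{iX\cdot\xi-isE}\,b(\xi,E)}{p(\xi)-E\mp i0}\,d\xi\,dE,\\
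I_2^\pm&=\iiint\frac{e^{iX\cdot\xi+iY\cdot\eta-isE}\,b(\xi,\eta,E)}{(p(\xi)-E\mp i0)(p(\eta)-E\mp i0)}\,d\xi\,d\eta\,dE.
\end{align*}
For every $N$ there is $N'$ such that
\[
|I_2^\pm|\lesssim\|b\|_{C^{N'}}\Big(\la s\ra^{-N}+\mathbf 1_{\{|X|+|Y|\sim|s|\ge1\}}\,\omega_p(s)\Big).
\]
The same bound, with $Y=0$, holds for $I_1^\pm$.
\end{lemma}

\begin{proof}
By conjugation it suffices to treat the sign $+$. We may assume $|X|\ge|Y|$. After a partition of unity and a Fourier series expansion, we may also assume that $b=b_1(\xi,E)b_2(\eta,E)$, with each factor supported in a patch.

By Lemma \ref{graph}, the $\eta$ integral is a superposition, of bounded total mass, of functions $e^{ig(E)}a(E)$. Here $a$ has bounded derivatives, and $g$ is concave and nondecreasing with $|g^{(k)}|\lesssim|Y|$ for $k\ge1$. Indeed, we take $g=Y_nh(E,\eta')$ if the patch is resonant and $Y_n>0$. Otherwise we take $g=0$ and absorb the phase in the rapid decay of $\Theta$. For $I_1^+$ we simply take $g=0$.

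Now apply Lemma \ref{graph} to the $\xi$ integral. It shows that $I_2^+$ is bounded, so let $|s|\ge1$. If $|X|\ll|s|$, integration by parts in $E$ gives $O(|s|^{-N})$. Let $|X|\gtrsim|s|$. If the patch is nonresonant, or if $X_n\le0$, the $\xi$ integral is $O(|X|^{-N})$, by the decay of $\Theta$ and integration by parts in $\xi'$. Otherwise the phase is
\[
X'\cdot\xi'+X_nh(E,\xi')+g(E)-sE,\qquad X_n>0.
\]
If $X_n\ll|X|$, its $\xi'$ gradient has size $|X|$. If $X_n\sim|X|\gg|s|$, its $E$ derivative has size $|X|$, because $g'\ge0$. In both cases we obtain $O(|X|^{-N})$. In the remaining case $X_n\sim|X|\sim|s|$, and \eqref{concave} applies.
\end{proof}

Let $\mathcal J=\mathcal J(t,x,y)$ be the set of $\lambda$ such that $|s|\ge1$ and $|s|$ is comparable, with the constants of Lemma \ref{waves}, to one of $|X|$, $|Y|$, $|X|+|Y|$, $|X-Y|$. When $\lambda$ is doubled, $|s|$ doubles, while each of these four quantities grows by a factor at most $\sqrt2$. Hence
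\begin{equation}\label{J}
\#\mathcal J\lesssim1\qquad\text{uniformly in }t,x,y.
\end{equation}

\begin{proposition}\label{free}
We have $\sum_\lambda|e^{-itH_0}\phi(H_0/\lambda)(x,y)|\lesssim\omega(t)$ and $\|e^{-itH_0}\|_{\LL}\sim\omega(t)$.
\end{proposition}

\begin{proof}
The $\lambda$th kernel is a constant times $\det\delta_\lambda\,(I_1^+-I_1^-)$, evaluated at $X-Y$. Also
\[
\sum_\lambda\det\delta_\lambda\,\la\lambda t\ra^{-N}\lesssim|\{P\le1/|t|\}|\le\omega(t).
\]
The upper bounds now follow from \eqref{scale} and \eqref{J}.

For the lower bound, let $\hat f\ge0$ be a bump function adapted to the John ellipsoid inscribed in $B_P(\xi_0,1/|t|)$. Then $\|f\|_1\lesssim1$. At $x=t\nabla P(\xi_0)$ the phase $x\cdot\xi-tP(\xi)$ varies by at most $1$ on the support of $\hat f$. Hence $|e^{-itH_0}f(x)|\gtrsim|B_P(\xi_0,1/|t|)|$.
\end{proof}

\subsection{Far field and near field}
Let $H=H_0+W$ with $W=wUw$ self-adjoint, and suppose that $H$ has no eigenvalue in $[\lambda/2,2\lambda]$. Put
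\[
T(z)=W-WR(z)W,\qquad \cT(\xi,\eta;z)=\la e_\xi,T(z)e_\eta\ra,\qquad T^\pm(E)=T(E\pm i0).
\]
Then $T=wUM^{-1}w$, $R=R_0-R_0TR_0$, and
\begin{equation}\label{optical}
T^+(R_0^+-R_0^-)T^-=T^--T^+.
\end{equation}
Choose $\beta\in C_c^\infty((\frac18,8))$ equal to $1$ on $[\frac14,4]$, and split
\[
R_0^\pm(E)=L^\pm(E)+L^\sharp(E),\qquad L^\pm(E)=\beta(H_0/\lambda)R_0^\pm(E).
\]
For $\frac12\le p(\xi)\le2$ and $E=\lambda p(\xi)$, define
\[
\tau_\xi=T^+(E)e_{\delta_\lambda\xi},\qquad \psi_\xi^\circ=e_{\delta_\lambda\xi}-L^+(E)\tau_\xi,\qquad \rho_\xi=L^\sharp(E)\tau_\xi,\qquad \psi_\xi=\psi_\xi^\circ-\rho_\xi.
\]
Thus $\psi_\xi$ is the generalized eigenfunction: $H\psi_\xi=E\psi_\xi$ and $\tau_\xi=W\psi_\xi$. We call $\psi^\circ_\xi$ its far field and $\rho_\xi$ its near field. The rescaled scattering amplitude is
\[
b_\lambda(\xi,\eta,E)=\lambda^{-1}\det\delta_\lambda\cdot\cT(\delta_\lambda\xi,\delta_\lambda\eta;\lambda E).
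\]

\begin{lemma}\label{decomp}
We have $e^{-itH}\phi(H/\lambda)=e^{-itH_0}\phi(H_0/\lambda)+K_\lambda+K_\lambda'$, where
\[
K_\lambda=-\frac1{2\pi i}\int e^{-itE}\phi(E/\lambda)\big(L^+T^+L^+-L^-T^-L^-\big)dE.
\]
Let $\mathbf b$ be the $C^{N'}$ norm of $b_\lambda$ on $\{p(\xi),p(\eta)\le8,\ \frac12\le E\le2\}$, and let $\mathbf r$ be the supremum over $x$ of the $C^{N'}$ norm of $\xi\mapsto\rho_\xi(x)$. With $\mathbf q=\la s\ra^{-N}+\mathbf 1_{\mathcal J}(\lambda)\,\omega_p(s)$,
\[
|K_\lambda(x,y)|\lesssim\det\delta_\lambda\cdot\mathbf b\,\mathbf q,\qquad
|K'_\lambda(x,y)|\lesssim\det\delta_\lambda\big(\mathbf r^2\la s\ra^{-N}+\mathbf r(1+\mathbf b)\,\mathbf q\big).
\]
\end{lemma}

\begin{proof}
By \eqref{optical}, $R^+-R^-=(1-R_0^+T^+)(R_0^+-R_0^-)(1-T^-R_0^-)$. Stone's formula therefore reads
\begin{equation}\label{stone}
e^{-itH}\phi(H/\lambda)(x,y)=\frac{\det\delta_\lambda}{(2\pi)^n}\int e^{-isp(\xi)}\phi(p(\xi))\,\psi_\xi(x)\overline{\psi_\xi(y)}\,d\xi.
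\end{equation}
Since $L^+-L^-=R_0^+-R_0^-$, the identity \eqref{optical} also gives
\[
(1-L^+T^+)(L^+-L^-)(1-T^-L^-)=(L^+-L^-)-L^+T^+L^++L^-T^-L^-.
\]
Hence the part of \eqref{stone} containing $\psi^\circ_\xi(x)\overline{\psi^\circ_\xi(y)}$ is the free term plus $K_\lambda$. After rescaling, $K_\lambda$ is $\det\delta_\lambda$ times a combination of integrals $I_2^\pm$, so Lemma \ref{waves} applies.

The other terms form $K_\lambda'$. In the term with two factors $\rho$ we integrate by parts in $\xi$. In the mixed terms we use
\begin{equation}\label{far}
\psi_\xi^\circ(x)=e^{iX\cdot\xi}-(2\pi)^{-n}\int e^{iX\cdot\eta}\,\frac{\beta(p(\eta))\,b_\lambda(\eta,\xi,p(\xi))}{p(\eta)-p(\xi)-i0}\,d\eta .
\end{equation}
The plane wave gives $I_1^+-I_1^-$ with amplitude of size $\mathbf r$. In the second term we first integrate in $\xi$ over the level set $p(\xi)=E$. This gives $I_1^\pm$ with amplitude of size $\mathbf r\mathbf b$.
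\end{proof}

\subsection{Low energy decay estimates}
Here $W=V$, $E_0=0$ and $\lambda\le\lambda_0$. The number $\lambda_0$ is so small that $H$ has no eigenvalue in $(0,2\lambda_0]$ and the asymptotics below apply. Note that $\det\delta_\lambda=\lambda^\gamma$.

\begin{lemma}\label{amplitude}
The functions $b_\lambda$ and all their derivatives are bounded, uniformly in $\lambda\le\lambda_0$, for bounded $\xi,\eta$ and $\frac12\le E\le2$.
\end{lemma}

\begin{proof}
By \eqref{MF} and \eqref{principle}, $\|\partial_z^kM^{-1}\|\lesssim|z|^{-1-k}$. Expand $\cT$ in $(\xi,\eta)$ to a high fixed order. Then
\[
b_\lambda(\xi,\eta,E)=\sum_{\alpha,\alpha'}\lambda^{\gamma-1+\la\alpha\ra+\la\alpha'\ra}\,t_{\alpha\alpha'}(\lambda E)\,\xi^\alpha\eta^{\alpha'}+O(1),\qquad t_{\alpha\alpha'}\in\cA.
\]
The sum is finite, and the remainder is bounded with all derivatives, both for $E\in[\frac12,2]$ and for $E=i$.

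The operator $R_0(i\lambda)T(i\lambda)R_0(i\lambda)=R_0(i\lambda)-R(i\lambda)$ has norm at most $2/\lambda$. Hence $|\la f,T(i\lambda)g\ra|\lesssim\lambda\|f\|_2\|g\|_2$ if $\hat f$ and $\hat g$ are supported in $\delta_\lambda\{|\xi|\le1\}$. After rescaling, this says that $b_\lambda(\cdot,\cdot,i)$ is the kernel of a uniformly bounded operator on $L^2(|\xi|\le1)$. The polynomials above lie in a fixed finite dimensional space, so their coefficients are bounded:
\[
|t_{\alpha\alpha'}(i\lambda)|\lesssim\lambda^{1-\gamma-\la\alpha\ra-\la\alpha'\ra}.
\]
Now apply \eqref{principle}.
\end{proof}

\begin{lemma}\label{local}
There are $\theta\in\mathbb Q$, $l\in\mathbb Z$ and a smooth $L^2$ valued function $\Psi(\xi)$, not identically zero on $\{\phi(P_0)>0\}$, with the following property. With $a(\lambda)=\lambda^{-\theta}|\log\lambda|^l$,
\[
w\psi_\xi=a(\lambda)\big(\Psi(\xi)+o(1)\big)\qquad(\lambda\to0)
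\]
in $L^2$, together with all $\xi$ derivatives. Consequently
\begin{equation}\label{dos}
\|w\phi(H/\lambda)w\|\sim\lambda^\gamma a(\lambda)^2=\lambda^\kappa|\log\lambda|^{2l},\qquad\kappa:=\gamma-2\theta.
\end{equation}
\end{lemma}

\begin{proof}
We have $w\psi_\xi=M(\lambda P_\lambda(\xi))^{-1}we_{\delta_\lambda\xi}$, and this formula makes sense on any compact subset of $\{\xi\ne0\}$ for small $\lambda$. Insert the expansion of $M^{-1}$, the Taylor series of $we_{\delta_\lambda\xi}$, and the expansion of $P_\lambda$ in fractional powers of $\lambda$. We obtain an expansion in powers $\lambda^{j/q}$, differentiable in $\xi$. Each coefficient is a finite sum of real analytic functions of $\xi\ne0$ multiplied by rational functions of $\log\lambda+\log P_0(\xi)$.

The coefficients do not all vanish. Indeed $we_{\delta_\lambda\xi}=Mw\psi_\xi$ and $\|M\|\lesssim\lambda^{-1}$, so $\|w\psi_\xi\|\gtrsim\lambda$. Expand the first nonzero coefficient in a Laurent series in $1/\log\lambda$, and take its first nonzero term. This defines $a$ and $\Psi$. The function $\Psi$ is real analytic, and $\{\phi(P_0)>0\}$ meets every component of $\R^n\setminus\{0\}$. So $\Psi$ does not vanish identically on this set, and \eqref{dos} follows from \eqref{stone} with $t=0$.
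\end{proof}

Put $A(\lambda)=1+a(\lambda)$. The next lemma says that the near field is never much larger than it is on a fixed ball.

\begin{lemma}\label{near}
We have $\sup_x|\partial_\xi^\alpha\rho_\xi(x)|\lesssim_\alpha A(\lambda)$. If $\theta>0$, then for $0<\theta'<\theta$ and any fixed $C$,
\begin{equation}\label{psidecay}
|\psi_\xi(x)|\lesssim a(\lambda)\varrho(x)^{-\theta'}\qquad\text{when }\varrho(x)\le C/\lambda.
\end{equation}
\end{lemma}

\begin{proof}
Until the last paragraph, every estimate is understood to hold also for all $\xi$ derivatives. Since $|V|\lesssim w^2$, Lemma \ref{local} gives $\|\la x\ra^N\tau_\xi\|_2\lesssim A$ for every $N$. Put $\theta_\alpha=\gamma-1+\la\alpha\ra$. The Taylor coefficients $c_\alpha(\xi)$ of $\widehat{\tau_\xi}$ at $0$ satisfy
\begin{equation}\label{moments}
|c_\alpha|\lesssim\min(A,\lambda^{-\theta_\alpha}).
\end{equation}
The second bound is Lemma \ref{amplitude}, because $\widehat{\tau_\xi}(\delta_\lambda\eta)=\lambda^{1-\gamma}b_\lambda(\eta,\xi,p(\xi))$.

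Write $\rho_\xi=\rho^{lo}+\rho^{hi}$, where $\rho^{hi}=\sum_{\nu>1}\phi(H_0/\nu)\rho_\xi$. Clearly $\|\rho^{hi}\|_2\lesssim A$. In $\rho^{lo}$, the sum of the pieces with $\nu<16\lambda$ is $O(1)$ by Lemma \ref{amplitude}. For $16\lambda\le\nu\le1$ we expand $\widehat{\tau_\xi}$ to a high fixed order. The monomial $c_\alpha\eta^\alpha$ contributes
\begin{equation}\label{shell}
c_\alpha\nu^{\theta_\alpha}k_{\alpha,\nu}(\delta_\nu x),\qquad \widehat{k_{\alpha,\nu}}(\eta)=\frac{\eta^\alpha\phi(P_\nu(\eta))}{P_\nu(\eta)-\lambda p(\xi)/\nu}.
\end{equation}
Here $k_{\alpha,\nu}=k_\alpha+O(\nu^\eps+\lambda/\nu)$ in $\cS$, where $\widehat{k_\alpha}=\eta^\alpha\phi(P_0)/P_0$. The Taylor remainder contributes $O(A\nu^\gamma\la\nu\varrho(x)\ra^{-N})$.

By \eqref{moments}, the sum over $\nu$ of \eqref{shell} is $O(A)$ if $\theta_\alpha>0$, and $O(1)$ if $\theta_\alpha<0$. If $\theta_\alpha=0$, then $c_\alpha=O(1)$, and the sum equals $c_\alpha k_\alpha(0)\ell(x)+O(1)$. Here $\ell(x)$ is the number of $\nu$ with $16\lambda\le\nu\le1/\varrho(x)$. Thus
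\[
\rho^{lo}(x)=c(\xi)\,\ell(x)+O(A),\qquad c(\xi)=\sum_{\theta_\alpha=0}c_\alpha k_\alpha(0).
\]
On the unit ball, $\rho^{lo}=\psi^\circ_\xi-\psi_\xi-\rho^{hi}$ has $L^2$ norm $O(A)$. Indeed, $\psi_\xi^\circ=O(1)$ there by \eqref{far} and Lemma \ref{graph}. On that ball $\ell(x)\sim|\log\lambda|$, while $\ell(x)\lesssim|\log\lambda|$ everywhere. Hence $|c(\xi)|\,|\log\lambda|\lesssim A$, and $\rho^{lo}=O(A)$ on $\R^n$.

The function $\psi^\circ_\xi-\rho^{lo}$ has bounded frequencies and is $O(A\la x\ra^{C})$, so the same bound holds for its $x$ derivatives. Moreover, $\rho^{hi}$ is obtained from $V(\psi^\circ_\xi-\rho^{lo}-\rho^{hi})$ by a Fourier multiplier of order $-d$. Since $V\in\cS$, induction on the Sobolev order shows that every Schwartz seminorm of $\rho^{hi}$ is $O(A)$. This proves the first claim.

Let $0<\theta'<\theta$ and $\varrho(x)\le C/\lambda$. Note that $\theta\le\gamma/2$, because the left side of \eqref{dos} is bounded. If $\theta_\alpha\ge\theta'$, the first bound in \eqref{moments} shows that the sum of \eqref{shell} is $O(A\varrho^{-\theta'})$. The same holds for the Taylor remainder and for $\rho^{hi}$. If $\theta_\alpha<\theta'$, the second bound in \eqref{moments} shows that the sum is $O((\lambda\varrho)^{-\theta'})$. The remaining parts of $\psi_\xi$ are $O(1)$. Since $1\lesssim(\lambda\varrho)^{-\theta'}\lesssim a(\lambda)\varrho^{-\theta'}$, we obtain \eqref{psidecay}.
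\end{proof}

Let $\chi(E)=\sum_{\lambda\le\lambda_0}\phi(E/\lambda)$, which vanishes for $E\le0$. For $|t|\ge1/\lambda_0$ let
\[
m(t)=\sum_{\lambda\le1/|t|}\lambda^\gamma a(\lambda)^2 ,
\]
and put $m(t)=1$ for smaller $|t|$.

\begin{proposition}\label{low}
We have $\|e^{-itH}\chi(H)\|_{\LL}\lesssim\omega(t)+m(t)$. For large $|t|$,
\[
\|we^{-itH}\chi(H)w\|_{L^2\to L^2}\sim m(t)\sim
\begin{cases}|t|^{-\kappa}(\log|t|)^{2l},&\kappa>0,\\ (\log|t|)^{2l+1},&\kappa=0,\end{cases}
\]
and $l\le-1$ in the second case.
\end{proposition}

\begin{proof}
The spectral density $\cD(E)=\pi^{-1}\Ima F(E)$ has a differentiable expansion as $E\to0^+$. By \eqref{dos}, its leading term is $E^{\kappa-1}|\log E|^{2l}\cD_0$ with $\cD_0\ne0$. The function $\la f,\cD(E)f\ra$ is integrable for every $f$. So either $\kappa>0$, or $\kappa=0$ and $l\le-1$. This gives the stated size of $m$.

Consider $\int e^{-itE}\chi\cD\,dE$ for large $t>0$. The dyadic piece with $E\sim\lambda$ is $O(\lambda^\gamma a(\lambda)^2\la\lambda t\ra^{-N})$. If $\kappa>0$, rescaling and dominated convergence show that the integral equals
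\[
t^{-\kappa}(\log t)^{2l}\big(\Gamma(\kappa)e^{-i\pi\kappa/2}\cD_0+o(1)\big).
\]
If $\kappa=0$, it equals $\int_0^{1/t}\cD\,dE+O((\log t)^{2l})$. In both cases its norm is comparable to $m(t)$. Negative $t$ follow by taking adjoints.

For the first claim we use Lemma \ref{decomp} with $\mathbf b\lesssim1$ and $\mathbf r\lesssim A(\lambda)$. Lemma \ref{caps}(ii) gives $\lambda^\gamma\omega_p(\lambda t)\lesssim|t|^{-\gamma}$ for $\lambda\in\mathcal J$. Hence
\[
\sum_{\lambda\le\lambda_0}\big(|K_\lambda|+|K_\lambda'|\big)\lesssim\sum_{\lambda\le\lambda_0}\lambda^\gamma A(\lambda)^2\la\lambda t\ra^{-N}+\sum_{\lambda\in\mathcal J,\ \lambda\le\lambda_0}A(\lambda)|t|^{-\gamma}.
\]
For $|t|<1/\lambda_0$ this is $O(1)$. For larger $|t|$ we use \eqref{J} and the bound $A(\lambda)\lesssim A(1/|t|)$ for $\lambda\ge1/|t|$. The result is $O(|t|^{-\gamma}+m(t))$. The free terms are covered by Proposition \ref{free}.
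\end{proof}

\subsection{Large energy decay estimates}

\begin{proposition}\label{high}
We have $\|e^{-itH}(1-\chi(H))P_{ac}(H)\|_{\LL}\lesssim\omega(t)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a fixed $\lambda$.} We first move the embedded eigenvalues away, in the spirit of \cite{AHS}. Let $u_j$ be an orthonormal basis of the eigenfunctions with positive eigenvalues $E_j$; there are finitely many. We have $(P-E_j)\hat u_j=-\widehat{Vu_j}$, and all derivatives of the right side lie in $L^2$. Since $\hat u_j\in L^2$, the right side vanishes on the regular level set $\{P=E_j\}$. Thus all derivatives of $\hat u_j$ lie in $L^2$, and elliptic regularity gives $u_j\in\cS$.

The operator $H'=H-\sum_j(E_j+1)\la u_j,\cdot\ra u_j$ has no positive eigenvalues, and
\[
e^{-itH'}\phi(H'/\lambda)=e^{-itH}\phi(H/\lambda)P_{ac}(H).
\]
After enlarging $w$, the perturbation $H'-H_0$ has the form $wUw$. By Theorem \ref{expansion}, the corresponding $b_\lambda$ and $w\psi_\xi$ are smooth. The induction used for $\rho^{hi}$ in Lemma \ref{near} shows that $\rho_\xi$ is a smooth function of $\xi$ with values in $\cS$. Lemma \ref{decomp} and \eqref{scale} now bound this piece by $C_\lambda\omega(t)$.

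\emph{Step 2: reduction to Born terms.} By Step 1 and Proposition \ref{free}, it suffices to show that for large $\lambda=\mu^d$, with $W=V$,
\begin{equation}\label{goal}
|K_\lambda|+|K_\lambda'|\lesssim\mu^{-1}\omega(t).
\end{equation}
Fix $N=n$ and the corresponding $N'$ in Lemma \ref{decomp}. Since $R_0^\pm$ commutes with derivatives, \eqref{agmon} shows that $VR_0^+(E)$ has norm $O(\mu^{1-d})$ on the weighted Sobolev space $\la x\ra^{-N''}H^{N''}$, for any fixed large $N''$. So $T^+=\sum_{k\ge1}(-1)^{k-1}V(R_0^+V)^{k-1}$ for large $\mu$. Taking $N'$ derivatives in the rescaled variables costs only a fixed power of $\mu$. In particular $\mathbf b\lesssim\mu^C$.

Write $V=V_\mu+(V-V_\mu)$, where $V_\mu$ is bounded in $\cS$, $\widehat{V_\mu}$ is supported in $|\eta|\le\mu^{1/2}$, and $V-V_\mu=O(\mu^{-\infty})$ in $\cS$. Let
\[
T_J=\sum_{k=1}^J(-1)^{k-1}V_\mu(R_0^+V_\mu)^{k-1}.
\]
Given $C'$, we can fix $J$ so large that $T^+-T_J$ contributes $O(\mu^{-C'})$ to both $\mathbf b$ and $\mathbf r$. The function $T_Je_{\delta_\lambda\xi}$ has frequencies within $J\mu^{1/2}$ of $\delta_\lambda\xi$, so $L^\sharp$ annihilates it. Hence $\mathbf r\lesssim\mu^{-C'}$. By Lemma \ref{decomp} and \eqref{scale}, the term $K_\lambda'$ and the contribution of $T^+-T_J$ to $K_\lambda$ satisfy \eqref{goal}. The term with $L^-T^-L^-$ is the adjoint of the term with $L^+T^+L^+$ at time $-t$. It remains to estimate
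\begin{equation}\label{born}
\int e^{-itE}\phi(E/\lambda)\,L^+V_\mu(R_0^+V_\mu)^{k-1}L^+\,dE,\qquad1\le k\le J.
\end{equation}

\emph{Step 3: the Born terms.} Decompose $\phi$ and the right factor $L^+$ into small patches. Each $V_\mu$ shifts the rescaled frequency by at most $\mu^{-1/2}$. So we may insert a cutoff to the doubled patch in every other resolvent, without changing the operator. All $k+1$ resolvents then have the form \eqref{conv}, with the same rotation and the same $h$.

As in \cite{JSS}, we decompose the potential into plane waves, but here only in the transverse variables:
\[
V_\mu(x)=\int e^{ix'\cdot\eta'}\widetilde V(\eta',x_n)\,d\eta',\qquad \iint|\widetilde V(\eta',r)|\,d\eta'dr\lesssim1.
\]
Fix the values $(\eta_j',r_j)$ for the $k$ potentials, and put $r_0=y_n$, $r_{k+1}=x_n$ and $\Lambda_j=\mu(r_{j+1}-r_j)$. The kernel of \eqref{born} is $\mu^{n+(1-d)k}$ times a superposition, of bounded total mass, of integrals
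\[
\iint e^{i\Phi}\prod_{j=0}^k\Theta_j(\Lambda_j;E,\xi'+\zeta_j)\,dE\,d\xi',\qquad
\Phi=\mu(x'-y')\cdot\xi'-sE+\sum_{j=0}^k\Lambda_jh(E,\xi'+\zeta_j).
\]
Here $\zeta_j=\mu^{-1}(\eta_1'+\dots+\eta_j')$ is small, and $\phi(E)$ is included in $\Theta_0$.

If $\Lambda_j<0$, we absorb $e^{i\Lambda_jh}$ in the rapidly decreasing factor $\Theta_j$. The remaining phase is concave. Let $\Lambda$ be the largest positive $\Lambda_j$, and let $\Lambda=0$ if there is none or if the patch is nonresonant. If $\Lambda\ll|s|$, integration by parts in $E$ gives $O(\la s\ra^{-N})$. Otherwise \eqref{concave} gives $O(\omega_p(\Lambda))$, which is $O(\omega_p(s))$. By \eqref{scale}, the kernel of \eqref{born} is $O(\mu^{(1-d)k}\omega(t))$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal N(t)$ be the left side of \eqref{equiv}, and let $\mathcal L(t)$ be the last term. Propositions \ref{low} and \ref{high} give $\mathcal N\lesssim\omega+m$. Since $\|wKw\|_{L^2\to L^2}\le\|w\|_2^2\|K\|_{\LL}$ for any operator $K$, they also give $m\lesssim\mathcal L+\omega$. The same inequality shows that $\mathcal L\lesssim\mathcal N$.

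Let $f_y$ denote the translate of $f$ by $y$. The point spectral subspace is finite dimensional. Hence Duhamel's formula shows that, for fixed $t$ and $f,g\in C_c^\infty$,
\[
\la g_y,e^{-itH}P_{ac}(H)f_y\ra\to\la g,e^{-itH_0}f\ra\qquad(|y|\to\infty).
\]
Thus $\mathcal N\ge\|e^{-itH_0}\|_{\LL}\sim\omega$. Altogether $\mathcal N\sim\omega+\mathcal L\sim\omega+m$. This proves \eqref{equiv} and (i), with
\begin{equation}\label{kstar}
\kappa_*=\min(\sigma,\kappa).
\end{equation}
For (ii), Lemma \ref{generic} below shows that $F$ is bounded near zero energy for all $g$ outside a discrete set. Then $M^{-1}=1-FU$ is bounded. Hence $a(\lambda)\lesssim1$, and $m(t)\lesssim|t|^{-\gamma}\lesssim\omega(t)$ for large $|t|$.
\end{proof}

\section{The proofs of Theorems \ref{expansion} and \ref{general}}\label{s4}

We use the following consequence of resolution of singularities; see \cite{Je} and \cite[Chapter 7]{AGV}. Let $a$ be smooth and supported in a fixed compact set. Let $I_a(s)$ be the density of the image of the measure $a(\xi)d\xi$ under $P-E_0$. Then $I_a$ is smooth for small $s\ne0$, and it has termwise differentiable expansions
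\begin{equation}\label{fibre}
I_a(s)\sim\sum_{j>-q}\ \sum_{k=0}^{n-1}c^\pm_{j,k}(a)\,|s|^{j/q}(\log|s|)^k,\qquad s\to\pm0,
\end{equation}
with $q$ independent of $a$. By the Banach--Steinhaus theorem, each coefficient and each remainder is controlled by finitely many derivatives of $a$. If $a$ vanishes near the critical points on $\{P=E_0\}$, then $I_a$ is smooth across $s=0$.

\begin{proof}[Proof of Theorem \ref{expansion}]
Choose $\chi_0\in C_c^\infty$ equal to $1$ near $\{P=E_0\}$. The operator $w(1-\chi_0(D))R_0(E_0+z)w$ is holomorphic near $z=0$. The rest of $\la f,G(z)g\ra$ is
\[
\int\frac{I_a(s)}{s-z}\,ds,\qquad a=(2\pi)^{-n}\chi_0\,\overline{\widehat{wf}}\;\widehat{wg},
\]
and every $C^N$ norm of $a$ is $O(\|f\|_2\|g\|_2)$.

The Cauchy transform of $s_\pm^r(\log|s|)^k$, cut off near $0$, is $z^r$ times a polynomial in $\log z$, plus a holomorphic function. The Cauchy transform of a $C^{N+1}$ function is $C^N$ up to the real axis. So \eqref{fibre} shows that $G\in\cA$, with coefficients polynomial in $\log z$ and with exponents greater than $-1$.

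The coefficient of each unbounded term is a distribution in $a$ supported in the critical set. This set is finite, so the coefficient depends on finitely many derivatives of $\widehat{wf}$ and $\widehat{wg}$ at finitely many points. It therefore defines an operator of finite rank. Thus
\[
G(z)=G_{\rm sing}(z)+G_0+O(|z|^\eps),
\]
where the range of $G_{\rm sing}(z)$ lies in a fixed finite dimensional space. The operator $G_0$ is compact, since $G(z)$ is compact for $\Ima z>0$.

Choose a finite rank orthogonal projection $S$ such that $(1-S)G_{\rm sing}=0$ and $\|(1-S)G_0U\|<1$. Put
\[
K=(1-S)GU,\qquad Z=SGU(1+K)^{-1},\qquad \Gamma=(1+Z)|_{SL^2}.
\]
Then $(1+K)^{-1}$ is bounded and belongs to $\cA$. We have $M=(1+Z)(1+K)$, and hence
\begin{equation}\label{inverse}
M^{-1}=(1+K)^{-1}(1-\Gamma^{-1}Z),\qquad \Gamma^{-1}=(1+K)M^{-1}|_{SL^2}.
\end{equation}
The entries of the matrix $\Gamma$ belong to $\cA$. By \eqref{MF} and the second identity, $\|\Gamma(i\lambda)^{-1}\|\lesssim\lambda^{-1}$. Therefore $|\det\Gamma(i\lambda)|\gtrsim\lambda^{\operatorname{rank}S}$, and $\det\Gamma$ is not flat. Cramer's rule gives $\Gamma^{-1}\in\cA$, and so $M^{-1},F\in\cA$.

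Let $U=U^*$. By the spectral theorem, $w\Pi w$ is the strong limit of $-i\lambda F(i\lambda)$ as $\lambda\to0^+$. By \eqref{inverse}, $F$ differs from $(1+K)^{-1}G=o(1/|z|)$ by an operator of rank at most $\operatorname{rank}S$. Since $w>0$, it follows that $\Pi$ has finite rank.

If $E_0$ is not a threshold, then $G$ and $\Gamma$ are smooth up to $z=0$, and $\det\Gamma$ vanishes there to finite order. So $F$ is a smooth function divided by a power of $z$. By \eqref{MF} the pole is at most simple, and its residue is $-w\Pi w$.
\end{proof}

\begin{lemma}\label{generic}
For all real $g$ outside a discrete set, $w(H+gw^2-E_0-z)^{-1}w$ is bounded as $z\to0$, at every threshold $E_0$.
\end{lemma}

\begin{proof}
The function $C(z)=w(H-iw^2-E_0-z)^{-1}w$ belongs to $\cA$, by Theorem \ref{expansion} with $U=V/w^2-i$. Suppose that $(H-iw^2-E_0-z)u=wf$ with $\Ima z>0$. Pairing with $u$ and taking imaginary parts gives $\|wu\|^2\le\|wu\|\,\|f\|$. So $\|C(z)\|\le1$. By \eqref{lead}, $C(z)$ converges in norm to a compact operator $C_0$.

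The function in the statement is $(1+(g+i)C)^{-1}C$. It is bounded unless $-1/(g+i)$ is an eigenvalue of $C_0$. There are only finitely many thresholds, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Parts (i) and (ii) were deduced from Theorem \ref{expansion} in Section \ref{s2}. For (iii) we write
\[
we^{-itH}P_{ac}(H)w=\int e^{-itE}\cD(E)\,dE,\qquad\cD(E)=\pi^{-1}\Ima\big(wR(E+i0)w\big).
\]
The density $\cD$ is smooth away from the thresholds. This includes the embedded eigenvalues, since the polar part there is self-adjoint on the real axis. By \eqref{agmon}, the derivatives of $\cD$ of order at least two are integrable at infinity. Only neighbourhoods of thresholds therefore contribute more than $O(|t|^{-N})$. Let $E$ be the signed distance to one of them.

On each side, $\cD$ is flat or has a leading term $|E|^r|\log|E||^l\cD_0$, and this term must be integrable. Hence $\|\partial_E^k\cD\|\lesssim|E|^{-1-k}|\log|E||^{-2}$. A dyadic decomposition gives the bound
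\[
\sum_{\lambda\le1/2}|\log\lambda|^{-2}\la\lambda t\ra^{-1}\lesssim(\log|t|)^{-1}.
\]

Now suppose that $F$ is bounded, as in Lemma \ref{generic}. Then $F=F_0(\log z)+O(|z|^\eps)$, with a rational function $F_0$ which is bounded at infinity. So $\|\partial_z^kF\|\lesssim|z|^{-k}|\log z|^{-2}$ for $k\ge1$. Thus $\cD$ is absolutely continuous, and integrating $F'$ along a semicircle gives
\[
\|\cD(E)-\cD(-E)\|\lesssim|\log|E||^{-2}.
\]
Integrate by parts once, gaining a factor $|t|^{-1}$. Split the resulting integral of $e^{-itE}\cD'$ with an even cutoff $\chi_1(tE)$, equal to $1$ near $0$. The outer part is $O((\log|t|)^{-2})$, by one more integration by parts. In the inner part, replacing $e^{-itE}$ by $1$ causes an error of the same size. Finally,
\[
\int\chi_1(tE)\cD'(E)\,dE=-\int_0^\infty t\chi_1'(tE)\big(\cD(E)-\cD(-E)\big)dE=O((\log|t|)^{-2}).\qedhere
\]
\end{proof}

\section{Classification by zero energy solutions}\label{s5}

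We return to the setting of Section \ref{s3}. Let $\chi_1\in C_c^\infty(\R^n)$ satisfy $0\le\chi_1\le1$ and equal $1$ near $0$. Put $\chi_\lambda(x)=\chi_1(\delta_\lambda x)$ for small $\lambda$.

\begin{lemma}\label{solutions}
Let $Hu=0$ and $\theta(u)>0$. For $0<\theta'<\min(\theta(u),\gamma)$ and $j\ge1$,
\begin{equation}\label{quasi}
|H^j(\chi_\lambda u)|\lesssim\lambda^{j+\theta'}\mathbf 1_{\{\varrho\sim1/\lambda\}}.
\end{equation}
If $\theta(u)<\gamma$, then $\theta(u)=\gamma-1+\la\alpha\ra$ for some $\alpha$, and for a suitable annulus, on which $\chi_\lambda=0$,
\begin{equation}\label{annulus}
\int_{\varrho\sim1/\lambda}|u|^2\gtrsim\lambda^{2\theta(u)-\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
By elliptic regularity $Vu\in\cS$. Let $\theta_0\le\infty$ be the least value of $\gamma-1+\la\alpha\ra$ for which $\partial^\alpha\widehat{Vu}(0)\ne0$. Put
\[
u_\nu=\phi(H_0/\nu)u=-\phi(H_0/\nu)H_0^{-1}Vu.
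\]
Then $\sum_{\nu>1}u_\nu\in\cS$. Suppose that $\theta_0<\infty$, and let $Q_0\ne0$ be the part of the Taylor series of $\widehat{Vu}$ of lowest weight $\la\alpha\ra$. Then $u_\nu(x)=\nu^{\theta_0}k_\nu(\delta_\nu x)$, where $\widehat{k_\nu}\to-\phi(P_0)Q_0/P_0$ in $\cS$ as $\nu\to0$. If $\theta_0=\infty$, the rescaled pieces are $O(\nu^\infty)$ in $\cS$.

Since $|u|\lesssim\varrho^{-\eps}$ for some $\eps\in(0,\gamma)$, the part of $u$ with frequencies in $\{P\lesssim\nu\}$ is $O(\nu^\eps)$ in $L^\infty$. Hence $\theta_0>0$ and $u=\sum_\nu u_\nu$. Summing, we find
\[
|\partial^\alpha u|\lesssim\varrho^{-\theta'-\la\alpha\ra}\qquad(0<\theta'<\theta_0).
\]
In particular $\theta(u)\ge\theta_0$.

Suppose that $\theta_0<\gamma$. By dominated convergence in the same sum, $\lambda^{-\theta_0}u(\delta_\lambda^{-1}X)$ converges locally uniformly on $\{X\ne0\}$. The limit is locally integrable on $\R^n$, and its Fourier transform equals $-Q_0/P_0$ away from $0$. So the limit is not zero. This proves $\theta(u)=\theta_0$ and \eqref{annulus}.

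Finally, $H(\chi_\lambda u)=[P(D),\chi_\lambda]u$ is supported where $\varrho\sim1/\lambda$. There $V$ and its derivatives are $O(\lambda^\infty)$. Every monomial $\xi^\alpha$ of $P$ has $\la\alpha\ra\ge1$, and \eqref{quasi} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
The last assertion is contained in Lemma \ref{solutions}. In view of \eqref{kstar} and $\sigma\le\gamma$, it suffices to prove two statements:
\begin{itemize}
\item[(a)] if $0<\theta(u)<\gamma$, then $\kappa\le|\gamma-2\theta(u)|$;
\item[(b)] if $\kappa<\gamma$, then there is a solution $u$ with $|\gamma-2\theta(u)|\le\kappa$.
\end{itemize}

(a) We may assume $\kappa>0$. Let $0<\kappa'<\kappa$, and let $\Pi$ be the projection onto $\ker H$. By \eqref{dos}, $\|w\mathbf 1_{(0,\nu]}(H)\|\lesssim\nu^{\kappa'/2}$ for all $\nu>0$. The negative spectrum is finite. A dyadic decomposition of the spectrum therefore gives, for a large integer $J$,
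\begin{equation}\label{test}
\|w(1-\Pi)g\|_2\lesssim\lambda^{\kappa'/2}\big(\|g\|_2+\lambda^{-J}\|H^Jg\|_2\big).
\end{equation}
Take $\theta'$ slightly smaller than $\theta(u)$.

Suppose that $\theta(u)\le\gamma/2$, and let $g=\chi_\lambda u$. By \eqref{quasi}, the right side of \eqref{test} is $O(\lambda^{\kappa'/2+\theta'-\gamma/2})$. By \eqref{annulus}, $u\notin L^2$. Hence $wu$ has positive distance from the finite dimensional space $w\Pi L^2$. Since $wg\to wu$, the left side of \eqref{test} is bounded below. Thus $\kappa'\le\gamma-2\theta'$.

Suppose that $\theta(u)>\gamma/2$, so that $u\in L^2$, and let $g=(1-\chi_\lambda)u$. The right side of \eqref{test} obeys the same bound. Now $\|wg\|_2=O(\lambda^\infty)$, while \eqref{annulus} gives
\[
\|w\Pi g\|_2\gtrsim\|\Pi g\|_2\gtrsim\la u,g\ra\gtrsim\lambda^{2\theta(u)-\gamma}.
\]
Thus $\kappa'/2+\theta'-\gamma/2\le2\theta(u)-\gamma$. In both cases (a) follows by letting $\kappa'\to\kappa$ and $\theta'\to\theta(u)$.

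(b) In Lemma \ref{local} we now have $\theta=(\gamma-\kappa)/2>0$. Choose $\xi$ with $\phi(P_0(\xi))>0$ and $\Psi(\xi)\ne0$. As $\lambda\to0$, the functions $\psi_\xi/a(\lambda)$ converge in $L^2_{\rm loc}$ to $u=\Psi(\xi)/w\ne0$, and $Hu=0$. By \eqref{psidecay}, $\theta(u)\ge\theta$. It remains to show that $\theta(u)\le\gamma-\theta$.

If not, choose positive numbers $\theta_1<\theta$ and $\theta_2<\min(\theta(u),\gamma)$ with $\theta_1+\theta_2>\gamma$. The eigenvalue equation gives
\[
P_\lambda(\xi)\,\big\la\chi_\lambda u,\psi_\xi/a(\lambda)\big\ra=\lambda^{-1}\big\la H(\chi_\lambda u),\psi_\xi/a(\lambda)\big\ra .
\]
The function $\varrho^{-\theta_1-\theta_2}$ is integrable. So by \eqref{psidecay} and dominated convergence, the left side tends to $P_0(\xi)\|u\|_2^2>0$. By \eqref{psidecay} and \eqref{quasi}, the right side is $O(\lambda^{\theta_1+\theta_2-\gamma})$, which tends to $0$. This contradiction proves (b).
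\end{proof}

\section{The proof of Theorem \ref{counter}}\label{s6}

Let $P_1$ be a real polynomial of degree at most $2N+1$ with the following jets of order $N$. At $\xi=0$ it agrees with the local inverse of $E\mapsto E+E^2$, and at $\xi=1$ with the local inverse of $E\mapsto1+E-E^2$, both taken near $E=0$. Put
\[
P(\xi)=P_1(\xi)+\xi^{2N}(\xi-1)^{2N}\sum_{j=0}^4c_j\xi^j,\qquad c_4>0.
\]
At $\xi=0$ and $\xi=1$, neither $P'$ nor $P''$ vanishes. At any other $\xi$, the affine maps $c\mapsto(P,P')(\xi)$ and $c\mapsto(P'',P''')(\xi)$ are onto $\R^2$. By Sard's theorem we can choose $c$ so that neither pair has a real common zero. Then $0$ is not a threshold, and $|P''|+|P'''|\gtrsim1$. Van der Corput's lemma gives the free rate $|t|^{-1/3}$.

The solutions $\xi_0(E)$ and $\xi_1(E)$ of $P(\xi)=E$ near $0$ and $1$ satisfy
\[
\Phi(E):=\tfrac12\big(\xi_0(E)+\xi_1(E)-1\big)-E=O(E^{N+1}).
\]
Take $V\in C_c^\infty$ with $\widehat V(1)\ne0$. For small $g$, the Neumann series shows that $T^\pm(E)=gV+O(g^2)$ is smooth near $E=0$. In particular, the local decay at these energies is rapid.

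Let $\chi_0$ and $\chi_1$ be cutoffs to small disjoint neighbourhoods of $0$ and $1$, equal to $1$ near these points. Let $\varphi\ge0$ be a cutoff to a much smaller neighbourhood of $E=0$. Consider the kernel of
\[
\mathcal K(t)=\chi_1(D)e^{-itH}\varphi(H)\chi_0(D)
\]
at $(x,y)=(t/2,-t/2)$, and insert $R^\pm=R_0^\pm-R_0^\pm T^\pm R_0^\pm$ in Stone's formula. The free terms vanish. By Lemma \ref{graph}, the term with $T^-$ is $O(t^{-\infty})$, and the term with $T^+$ equals
\[
\frac{e^{it/2}}{2\pi i}\int e^{it\Phi(E)}\,\frac{\varphi(E)\,\cT(\xi_1(E),\xi_0(E);E)}{P'(\xi_0(E))P'(\xi_1(E))}\,dE+O(t^{-\infty}).
\]
The amplitude does not vanish at $E=0$, since $\cT(1,0;0)=g\widehat V(1)+O(g^2)$. The analytic phase $\Phi$ vanishes there to order at least $N+1$. The method of stationary phase gives $\|\mathcal K(t)\|_{\LL}\gtrsim t^{-1/(N+1)}$ for large $t$.

On the other hand, $\mathcal K(t)$ is the convolution in time of $\chi_1(D)e^{-itH}P_{ac}(H)\chi_0(D)$ with a Schwartz function. These operators are uniformly bounded from $L^1$ to $L^\infty$. So a bound $\|e^{-itH}P_{ac}(H)\|_{\LL}=O(t^{-1/N})$ would give the same bound for $\mathcal K(t)$, which is impossible. \qed

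\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975), 151--218.

\bibitem{AHS} S. Agmon, I. Herbst and E. Skibsted, \emph{Perturbation of embedded eigenvalues in the generalized $N$-body problem}, Comm. Math. Phys. 122 (1989), 411--438.

\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, \emph{Singularities of Differentiable Maps, Vol. II}, Birkh\"auser, 1988.

\bibitem{BNW} J. Bruna, A. Nagel and S. Wainger, \emph{Convex hypersurfaces and Fourier transforms}, Ann. of Math. 127 (1988), 333--365.

\bibitem{CHHZ1} H. Cheng, S. Huang, T. Huang and Q. Zheng, \emph{Pointwise estimates for the fundamental solutions of higher order Schr\"odinger equations in low odd dimensions}, arXiv:2401.04969.

\bibitem{CHHZ2} H. Cheng, S. Huang, T. Huang and Q. Zheng, \emph{Pointwise estimates for the fundamental solutions of higher order Schr\"odinger equations in odd dimensions II: high dimensional case}, arXiv:2409.00117.

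\bibitem{CSWY1} H. Cheng, A. Soffer, Z. Wu and X. Yao, \emph{The $L^p$-boundedness of wave operators for higher order Schr\"odinger operator with zero singularities in low odd dimensions}, arXiv:2505.07009.

\bibitem{CSWY2} H. Cheng, A. Soffer, Z. Wu and X. Yao, \emph{The $L^p$-boundedness of wave operators for higher order Schr\"odinger operator with zero singularities in low even dimensions}, arXiv:2611.35476.

\bibitem{EGG} M. B. Erdo\u{g}an, M. Goldberg and W. R. Green, \emph{Counterexamples to $L^p$ boundedness of wave operators for classical and higher order Schr\"odinger operators}, arXiv:2206.12929.

\bibitem{EG} M. B. Erdo\u{g}an and W. R. Green, \emph{The $L^p$-continuity of wave operators for higher order Schr\"odinger operators}, Adv. Math. 404 (2022).

\bibitem{EGT} M. B. Erdo\u{g}an, W. R. Green and E. Toprak, \emph{On the fourth order Schr\"odinger equation in three dimensions: dispersive estimates and zero energy resonances}, J. Differential Equations 271 (2021), 152--185.

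\bibitem{FSWY} H. Feng, A. Soffer, Z. Wu and X. Yao, \emph{Decay estimates for higher-order elliptic operators}, Trans. Amer. Math. Soc. 373 (2020), 2805--2859.

\bibitem{GT} W. R. Green and E. Toprak, \emph{On the fourth order Schr\"odinger equation in four dimensions: dispersive estimates and zero energy resonances}, J. Differential Equations 267 (2019), 1899--1954.

\bibitem{ISS} A. Iosevich, E. Sawyer and A. Seeger, \emph{On averaging operators associated with convex hypersurfaces of finite type}, J. Anal. Math. 79 (1999), 159--187.

\bibitem{Je} P. Jeanquartier, \emph{D\'eveloppement asymptotique de la distribution de Dirac attach\'ee \`a une fonction analytique}, C. R. Acad. Sci. Paris S\'er. A 271 (1970), 1159--1161.

\bibitem{JK} A. Jensen and T. Kato, \emph{Spectral properties of Schr\"odinger operators and time-decay of the wave functions}, Duke Math. J. 46 (1979), 583--611.

\bibitem{JN} A. Jensen and G. Nenciu, \emph{A unified approach to resolvent expansions at thresholds}, Rev. Math. Phys. 13 (2001), 717--754.

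\bibitem{JSS} J.-L. Journ\'e, A. Soffer and C. D. Sogge, \emph{Decay estimates for Schr\"odinger operators}, Comm. Pure Appl. Math. 44 (1991), 573--604.

\bibitem{LSW} A. Laptev, O. Safronov and T. Weidl, \emph{Bound state asymptotics for elliptic operators with strongly degenerated symbols}, in: Nonlinear Problems in Mathematical Physics and Related Topics I, Kluwer/Plenum, 2002.

\bibitem{LSY} P. Li, A. Soffer and X. Yao, \emph{Decay estimates for fourth-order Schr\"odinger operators in dimension two}, J. Funct. Anal. 284 (2023).

\bibitem{MS} J. M\"uller and A. Strohmaier, \emph{The theory of Hahn-meromorphic functions, a holomorphic Fredholm theorem, and its applications}, Anal. PDE 7 (2014), 745--770.

\bibitem{Mu} M. Murata, \emph{Asymptotic expansions in time for solutions of Schr\"odinger-type equations}, J. Funct. Anal. 49 (1982), 10--56.

\bibitem{Sc} W. Schlag, \emph{Dispersive estimates for Schr\"odinger operators in dimension two}, Comm. Math. Phys. 257 (2005), 87--117.

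\bibitem{Sz} H. Schulz, \emph{Convex hypersurfaces of finite type and the asymptotics of their Fourier transforms}, Indiana Univ. Math. J. 40 (1991), 1267--1275.

\bibitem{SWY} A. Soffer, Z. Wu and X. Yao, \emph{Decay estimates for bi-Schr\"odinger operators in dimension one}, Ann. Henri Poincar\'e 23 (2022), 2683--2744.

\bibitem{WY} Z. Wan and X. Yao, \emph{Time-decay estimates for two-dimensional fourth-order Schr\"odinger operators with threshold singularities}, arXiv:2608.18916.

\bibitem{Ya} K. Yajima, \emph{The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators}, J. Math. Soc. Japan 47 (1995), 551--581.

\bibitem{ZYF} Q. Zheng, X. Yao and D. Fan, \emph{Convex hypersurfaces and $L^p$ estimates for Schr\"odinger equations}, J. Funct. Anal. 208 (2004), 122--139.

\end{thebibliography}

\end{document}
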